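# Breaking the cube-root barrier for Label Cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** For worst-case Label Cover instances with $N$ labels in total, we give deterministic polynomial-time approximation algorithms with ratio $O(N^{0.268})$ for Max 2-CSP (Max-Rep) and $O(N^{0.178})$ for Min-Rep. The best known exponent for both problems had been $1/3$ since 2009. For satisfiable projection games we improve the exponent from about $0.233$ to $1/5+\varepsilon$.

## 1. Problems and results

An instance is a simple bipartite graph $(V_1,V_2,E)$ with $N$ vertices, called *labels*. Each side is partitioned into *variables*. The edges between a left variable and a right variable, if there are any, form a *constraint*.

A set $S$ of labels *covers* a constraint if it contains both ends of one of its edges. Let $\operatorname{cov}(S)$ be the number of constraints covered. An *assignment* is a set with at most one label from each variable.

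- **Max-Rep** asks for an assignment maximizing $\operatorname{cov}$. **Max 2-CSP** is the version in which the graph need not be bipartite. There we also allow nonnegative edge weights and maximize the weight inside the assignment.
- **Min-Rep** asks for a smallest set of labels covering every constraint.
- A **projection game** is a Max-Rep instance in which each left label has at most one neighbor in each right variable. It is *satisfiable* if some assignment covers every constraint.

With a common alphabet, $N$ is the number of variables times the alphabet size.

### Previous results

Peleg [7] gave an $O(\sqrt N)$-approximation for Max-Rep. Charikar, Hajiaghayi and Karloff [2] obtained $O(N^{1/3})$ for Max-Rep and $\tilde O(N^{1/3})$ for Min-Rep. To my knowledge, it has remained open whether either exponent can be improved in the worst case.

For satisfiable projection games, Manurangsi and Moshkovitz [6] obtained $O(N^{1/4})$. Chlamtáč, Manurangsi, Moshkovitz and Vijayaraghavan [4] improved this to about $N^{0.233}$. They also identified the "log-density threshold" exponents $1/4$ for 2-CSPs and $3-2\sqrt2\approx0.172$ for projection games, and attained them, up to $\varepsilon$, on semi-random instances.

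### New results

**Theorem 1.** For every fixed $\varepsilon>0$, each problem below has a deterministic polynomial-time $O(N^{c+\varepsilon})$-approximation algorithm on worst-case instances.

| Problem | Previous exponent | New exponent $c$ |
|---|---|---|
| (a) Max-Rep and Max 2-CSP | $1/3$ [2] | $2-\sqrt3<0.268$ |
| (b) Min-Rep | $1/3$ [2] | $(3-\sqrt7)/2<0.178$ |
| (c) Satisfiable projection games | $\approx0.233$ [4] | $1/5$ |

### The idea

Our method resembles the algorithm of Cygan, Grandoni, Leonardi, Mucha, Pilipczuk and Sankowski [5] for two-layer intersection covering, where a request must be covered by an item in each layer. Their algorithm guesses an item in one layer, restricts the instance to the requests that this item covers, solves the restriction, and greedily keeps the piece with the best ratio. Their analysis shows that either some optimal item is heavy, so that restricting to it pays off, or all are light, so that a trivial piece is good.

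Label Cover is not considered in [5], but it has the same shape: edges are requests, labels are items, and $V_1,V_2$ are the layers. Our method differs from theirs in two ways.

1. We iterate the restriction, in either layer, and allow restriction to any set of items produced by earlier restrictions.
2. We replace the single heavy/light threshold by a sliding rate $\lambda$. A restriction that shrinks the optimum by a factor $K$ pays off if it shrinks the instance by $K^{1+\lambda}$.

Lowering $\lambda$ gives a chain of sub-instances. We show that if none of them rounds well, the instance must have more than $N$ labels.

Comparing the instance with the optimum on a logarithmic scale is the log-density method of [1]. Degree bucketing is used as in [3], and removing partial assignments one at a time is used in [6]. The chain resembles a Harder–Narasimhan filtration. The proofs below use no results from these papers.

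## 2. Reduction to finding one good piece

From now on $N$ is a sufficiently large upper bound on the number of labels, and $L=1+\log_2N$.

**Proposition 2.** Fix $a\in(0,1)$ and $\varepsilon>0$. In polynomial time one can compute a list of label sets with the following property. Let $H^*\subseteq E$ be any set of $m\ge1$ edges, with $k_i$ endpoints in $V_i$.

(a) If $a>2-\sqrt3$ and the endpoints of $H^*$ form an assignment, then the list contains an assignment $S$ with $\operatorname{cov}(S)>0$ and
$$\frac{|S\cap V_i|}{\operatorname{cov}(S)}\le N^{a+\varepsilon}\,\frac{k_i}{m}\qquad(i=1,2).$$

(b) If $a>(3-\sqrt7)/2$ and $H^*$ has at most one edge in each constraint, then the list contains a set $S$ with $\operatorname{cov}(S)>0$ and
$$\frac{|S|}{\operatorname{cov}(S)}\le N^{a+\varepsilon}\,\frac{k_1+k_2}{m}.$$

(c) Statement (a) holds for every $a>1/5$ if the instance is a projection game in which every left label has degree at most $4L^2m/k_1$.

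**Proof of Theorem 1 from Proposition 2.** It suffices to obtain ratio $N^{a+\varepsilon}\operatorname{polylog}N$ in each case.

*Min-Rep.* Repeatedly take the listed set minimizing $|S|/\operatorname{cov}(S)$, delete the constraints it covers, and recompute the list. When $m$ constraints remain, let $H^*$ contain, for each of them, one edge inside the optimal solution. Then $k_1+k_2\le\mathrm{OPT}$. So we pay at most $N^{a+\varepsilon}\mathrm{OPT}/m$ per newly covered constraint, and $O(N^{a+\varepsilon}\log N)\cdot\mathrm{OPT}$ in total.

*Max-Rep.* Let $O$ be the set of edges inside an optimal assignment. There are powers of two $\kappa_1,\kappa_2$ such that
$$H=\{e\in O:\text{ the end of $e$ in $V_i$ has $O$-degree in }[\kappa_i,2\kappa_i)\text{ for }i=1,2\}$$
has size at least $|O|/L^2$. The set $H$ has at most $|O|/\kappa_i$ endpoints in $V_i$.

Try all $\kappa_1,\kappa_2$, and put $w(S)=\kappa_1|S\cap V_1|+\kappa_2|S\cap V_2|$. While edges remain, take the listed assignment minimizing $w(S)/\operatorname{cov}(S)$, delete the variables it uses, and recompute the list. The union of the chosen sets is an assignment.

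A step deletes at most $2w(S)$ edges of $H$. So while the total weight already chosen is at most $|H|/4$, the surviving part $H^*$ of $H$ has $m\ge|H|/2$ edges, and $\kappa_ik_i/m\le2L^2$. By (a), the next set has $w(S)/\operatorname{cov}(S)\le4L^2N^{a+\varepsilon}$. We therefore cover at least $|H|/(16L^2N^{a+\varepsilon})$ constraints.

*Satisfiable projection games.* Here the $O$-degree of an optimal label is the number of constraints at its variable. Given $\kappa_1,\kappa_2$, we thus know which constraints meet $H$, and we delete all others. Every left label now has degree less than $2\kappa_1\le4L^2m/k_1$. The preceding argument applies with (c).

*Max 2-CSP.* Discard edges of weight less than $w_{\max}/N^2$, which loses at most half of the optimum. Split the rest into $O(\log N)$ classes in which weights agree within a factor of two. Number the variables in binary. Each bit position defines a bipartition, and every edge crosses one of these bipartitions. Solve the resulting $O(\log^2N)$ Max-Rep instances and return the best solution. ∎

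## 3. Candidates and pairs

Write $\lg=\log_N$. The notation $o(1)$ refers to $N\to\infty$ with all other constants fixed.

We use seven maps on $E$:

- the two endpoints $\pi_1,\pi_2$ of an edge;
- its two variables $\nu_1,\nu_2$;
- its constraint $\sigma$;
- the pairs $\sigma_i=(\pi_i,\sigma)$ for $i=1,2$.

For such a map $\pi$ and $e\in A\subseteq E$, the *$\pi$-degree of $e$ in $A$* is $|\{e'\in A:\pi(e')=\pi(e)\}|$. The *$A$-type* of $e$ lists its seven degrees, each rounded down to a power of two. This partitions $A$ into $N^{o(1)}$ *type classes*.

The restriction of $A$ to the side-$i$ labels of $B$ is
$$A[i,B]=\{e\in A:\pi_i(e)\in\pi_i(B)\}.$$

Let $\mathcal F_0$ consist of $E$ and all single-edge sets. Let $\mathcal F_{t+1}$ consist of the members of $\mathcal F_t$, their type classes, and all sets $A[i,B]$ with $A,B\in\mathcal F_t$. For constant $t$, the family $\mathcal F_t$ can be computed in polynomial time. The restrictions used in [5] correspond to the sets $E[i,\{e\}]$.

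The algorithm rounds every member of $\mathcal F_T$ for a constant $T$. The remaining objects in this section and the next appear only in the analysis.

A *pair* is $(G,H)$ with $\emptyset\ne H\subseteq G\subseteq E$. Group the edges of $H$ by their $G$-type and $H$-type together. Let $H^\circ$ be a largest group, with ties broken by a fixed rule. Let $G^\circ$ be the type class of $G$ that contains $H^\circ$.

Let $N^{D_i}$ and $N^{d_i}$ be the rounded $\pi_i$-degrees of the edges of $H^\circ$ in $G$ and in $H$, respectively. Define
$$g=\lg|G|,\qquad h=\lg|H|,\qquad q_i=g-D_i,\qquad p_i=h-d_i,$$
$$J_i=D_i-d_i\ge0,\qquad s=p_1+p_2-h,\qquad I=(q_1+q_2-g)-s.$$
Informally, $G$ and $H$ have $N^{q_i}$ and $N^{p_i}$ labels on side $i$. The edge density of $H$ is $N^{-s}$, which is $N^I$ times that of $G$.

Counting edges by their endpoints gives
$$\lg|H^\circ|\ge h-o(1),\qquad \lg|\pi_i(G^\circ)|\le q_i,\qquad p_i-o(1)\le\lg|\pi_i(H^\circ)|\le p_i. \tag{1}$$
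In particular, some label on side $i$ lies in at least $N^{d_i-o(1)}$ edges of $H^\circ$. The definitions also give
$$p_{3-i}=s+d_i,\qquad q_{3-i}=I+s+d_i+J_i,\qquad g-h=I+J_1+J_2. \tag{2}$$

## 4. The chain

Fix $H^*$ as in Proposition 2, and put $\delta_i=\lg(m/k_i)$. Let $M$ be a large integer, depending only on $a$ and $\varepsilon$. Set
$$\eta=1/M,\qquad\tau=\eta^5,\qquad r=M^3-M,\qquad\lambda_j=M-j\eta^2\quad(0\le j\le r).$$
Thus $\lambda_0=M$ and $\lambda_r=\eta$. The constants in $O(\eta)$ and $O(\sqrt\eta)$ below are absolute. We take $N$ large enough that $o(1)$ terms can be absorbed into $\tau$.

Put $B_{r+1}=0$. For $j=r,\dots,0$ put
$$\beta_j=\tau/(B_{j+1}+5),\qquad B_j=1+\lceil4M/\beta_j\rceil.$$

Start with $(G^\circ_{-1},H^\circ_{-1},t_{-1})=(E,H^*,0)$. At stage $j=0,\dots,r$, choose $(G_j,H_j,t_j)$ to minimize
$$\lg|G|-(1+\lambda_j)\lg|H|+\beta_jt$$
over all pairs $(G,H)$ and integers $t>t_{j-1}$ such that
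$$G\subseteq G^\circ_{j-1},\qquad H\subseteq H^\circ_{j-1},\qquad G\in\mathcal F_t.$$

The *default triple* $(G^\circ_{j-1},H^\circ_{j-1},t_{j-1}+1)$ is feasible. The sum of the first two terms of the objective always lies in $[-2M,2]$, so $t_j\le t_{j-1}+B_j$. Hence every $G_j^\circ$ belongs to $\mathcal F_T$, where $T=1+\sum_jB_j$ is a constant.

A subscript $j$ denotes a parameter of the pair $(G_j,H_j)$.

Minimality has the following consequence. If $(G'',H'')$ is a pair with $G''\subseteq G_j$, $H''\subseteq H_j$ and $G''\in\mathcal F_{t_j+B_{j+1}+5}$, then
$$g_j-\lg|G''|\le(1+\lambda_j)(h_j-\lg|H''|)+\tau. \tag{3}$$

**Lemma 3.** Fix a stage $j$ and omit its subscript.

1. $\lg|G^\circ|\ge g-2\tau$.
2. Let $(G',H')$ be a pair with $G'\subseteq G^\circ$, $H'\subseteq H^\circ$ and $G'\in\mathcal F_{t_j+B_{j+1}+3}$. Its parameters satisfy
$$q_i-q_i'\le(1+\lambda)(p_i-p_i')+2\tau\qquad(i=1,2).$$
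3. $I\le\lambda s+3\tau$.

*Proof.* For part 1, apply (3) to $(G^\circ,H^\circ)$ and use (1).

For part 2, take $G''=G[i,G'^\circ]$ and $H''=H[i,H'^\circ]$. This is a pair to which (3) applies. Every label in $\pi_i(G'^\circ)$ has $G$-degree less than $2N^{D_i}$. Every label in $\pi_i(H'^\circ)$ has $H$-degree at least $N^{d_i}$. By (1),
$$\lg|G''|\le q_i'+D_i+o(1),\qquad\lg|H''|\ge p_i'+d_i-o(1).$$
Substitute these into (3).

For part 3, choose a right label lying in at least $N^{d_2-o(1)}$ edges of $H^\circ$, and let $e$ be one of these edges. Apply part 2 with $i=1$ to the stars $G'=G^\circ[2,\{e\}]$ and $H'=H^\circ[2,\{e\}]$. Their left degrees are $1$, so $q_1'\le D_2+o(1)$ and $p_1'\ge d_2-o(1)$. By (2), we obtain $I+s\le(1+\lambda)s+3\tau$. ∎

For a parameter $x$, write $\Delta x=x_j-x_{j+1}$. Since $H_{j+1}\subseteq H_j^\circ$, we have $\Delta h\ge0$ and $\Delta d_i\ge0$.

**Lemma 4.** There are $\zeta_j\ge0$ with $\sum_{j<r}\zeta_j\le7\eta^2$ such that, for every $j<r$,
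$$\Delta J_i\ge\lambda_j\Delta d_i-\zeta_j,\qquad\Delta I\le\lambda_j\Delta s+\zeta_j.$$

*Proof.* Comparing stage $j+1$ with its default triple gives
$$\Delta g\ge(1+\lambda_{j+1})\Delta h-\tau=(1+\lambda_j)\Delta h-\eta^2\Delta h-\tau.$$
Lemma 3(2), applied to $(G_{j+1},H_{j+1})$, gives
$$\Delta q_i\le(1+\lambda_j)\Delta p_i+2\tau.$$
Put $\zeta_j=\eta^2\Delta h+5\tau$. From $D_i=g-q_i$ and $I+s=q_1+q_2-g$ we get
$$\Delta D_i\ge(1+\lambda_j)\Delta d_i-\zeta_j,\qquad\Delta(I+s)\le(1+\lambda_j)\Delta s+\zeta_j.$$
These are the two claimed inequalities. Finally, $\sum\zeta_j\le2\eta^2+5r\tau\le7\eta^2$. ∎

Define the *degree loss* and the *slack* at stage $j$ by
$$\ell_{i,j}=d_{i,0}-d_{i,j},\qquad\xi_j=s_j-I_j/\lambda_j.$$
Lemma 3(3) gives $\xi_j\ge-\eta$.

Put $\lambda_{-1}=\infty$. Define step functions on $(\eta,\infty)$ by $\ell_i(\lambda)=\ell_{i,j}$ and $I(\lambda)=I_j$ for $\lambda_j<\lambda\le\lambda_{j-1}$. Each $\ell_i$ is nonnegative and nonincreasing, and vanishes for $\lambda>M$.

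**Lemma 5 (size inequality).** For $i=1,2$ and $0\le n\le r$,
$$d_{i,0}\ge\delta_i-3\eta,\qquad J_{i,0}\ge\int_\eta^\infty\ell_i(\lambda)\,d\lambda-7\eta^2, \tag{4}$$
$$d_{i,0}+I_0+\int_\eta^\infty\ell_i(\lambda)\,d\lambda+\int_{\lambda_n}^\infty\frac{I(\lambda)}{\lambda^2}\,d\lambda+\xi_n\le1+O(\eta). \tag{5}$$

*Proof.* Comparing stage $0$ with its default triple gives $(1+M)(\lg m-h_0)\le2$. By (1), $p_{i,0}\le\lg k_i+o(1)$. Since $d_{i,0}=h_0-p_{i,0}$, the first bound in (4) follows.

By Lemma 4, $J_{i,r}\ge0$ and summation by parts,
$$J_{i,0}+7\eta^2\ge\sum_{j<r}\lambda_j(\ell_{i,j+1}-\ell_{i,j})\ge\sum_{j=1}^r\ell_{i,j}(\lambda_{j-1}-\lambda_j)=\int_\eta^\infty\ell_i(\lambda)\,d\lambda.$$
Similarly, using $\lambda_j\ge\eta$,
$$s_0+7\eta\ge\sum_{j<n}\frac{I_j-I_{j+1}}{\lambda_j}+\frac{I_n}{\lambda_n}+\xi_n=\int_{\lambda_n}^\infty\frac{I(\lambda)}{\lambda^2}\,d\lambda+\xi_n.$$

There are at most $N$ labels, so $|G_0^\circ|\le2N^{1+D_{3-i,0}}$. Lemma 3(1) then gives $q_{3-i,0}\le1+3\tau$. Substituting the last two displays into $q_{3-i,0}=I_0+s_0+d_{i,0}+J_{i,0}$ proves (5). ∎

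## 5. Rounding

In this section we fix a stage and omit its subscript.

**Lemma 6.** Suppose the endpoints of $H^*$ form an assignment. From $G^\circ$ one can compute in polynomial time an assignment $S$ with
$$\lg\frac{\operatorname{cov}(S)}{|S\cap V_i|}\ge\delta_i-\ell_i-I-4\eta\qquad(i=1,2).$$

*Proof.* Let $A_i$ be the rounded $\nu_i$-degree in $G$ of the edges of $G^\circ$. On side $i$, the set $G^\circ$ meets at most $|G|/A_i$ variables, and at most $2A_i/N^{D_i}$ labels in each of them. The labels of $\pi_i(H^\circ)$ lie in distinct variables, so (1) gives $A_i\le N^{g-p_i+o(1)}$.

In each variable met by $G^\circ$, choose uniformly and independently one of the labels met by $G^\circ$. Distinct edges inside an assignment lie in distinct constraints. The method of conditional expectations therefore finds $S$ with
$$\operatorname{cov}(S)\ge|G^\circ|\,\frac{N^{D_1+D_2}}{4A_1A_2},\qquad|S\cap V_i|\le\frac{|G|}{A_i}.$$
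By Lemma 3(1) and (2),
$$\lg\frac{\operatorname{cov}(S)}{|S\cap V_i|}\ge D_1+D_2-g+p_{3-i}-3\tau=d_i-I-3\tau.$$
Now use $d_i=d_{i,0}-\ell_i$ and (4). ∎

**Lemma 7.** Suppose $H^*$ has at most one edge in each constraint. Suppose also that $\ell_1,\ell_2\le a$ and $I+\ell_1+\ell_2\le2a$. From $G^\circ$ one can compute in polynomial time a list containing a set $S$ with $\operatorname{cov}(S)>0$ and
$$|S|/\operatorname{cov}(S)\le N^{a+4\eta}(k_1+k_2)/m.$$

*Proof.* Let $C,C_1,C_2$ be the rounded $\sigma$-, $\sigma_1$- and $\sigma_2$-degrees in $G$ of the edges of $G^\circ$. The edges of $H^\circ$ lie in distinct constraints, so
$$C\le|G|/|H^\circ|\le N^{I+J_1+J_2+o(1)}.$$
Some label on side $i$ lies in at least $N^{d_i-o(1)}$ edges of $H^\circ$. The constraint of each such edge contains at least $C_i$ edges of $G$ at this label. The label has $G$-degree less than $2N^{D_i}$, so $C_i\le N^{J_i+o(1)}$.

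For $i=1,2$, let $\rho_{3-i}$ be
$$N^{\ell_i-a-J_i}=N^{d_{i,0}-a-D_i}$$
rounded down to a power of two. Then $N^{-3}\le\rho_1,\rho_2\le1$. Put each label of $\pi_i(G^\circ)$ into $S$ with probability $\rho_i$. Make these choices pairwise independent on each side, with the two sides independent of each other.

Call an edge of $G^\circ$ *kept* if both its ends are in $S$. Let $X_e$ be the number of kept edges in the constraint of $e$. For $e\in G^\circ$, the hypotheses give
$$\mathbb E[X_e\mid e\text{ kept}]\le1+2\rho_2C_1+2\rho_1C_2+2\rho_1\rho_2C\le N^{o(1)}.$$
We have $\operatorname{cov}(S)\ge\sum_{e\text{ kept}}1/X_e$. Jensen's inequality and Lemma 3(1) give
$$\mathbb E\operatorname{cov}(S)\ge\rho_1\rho_2N^{g-2\tau-o(1)}.$$
Also $\mathbb E|S\cap V_i|\le\rho_iN^{g-D_i}$. Hence
$$\frac{\mathbb E|S\cap V_i|}{\mathbb E\operatorname{cov}(S)}\le N^{a-d_{i,0}+3\tau}\le N^{a+4\eta}\frac{k_i}{m}.$$
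Summing over $i$ shows that some outcome has the required ratio.

To find it, try all powers of two $\rho_1,\rho_2\in[N^{-3},1]$. For each choice, enumerate the standard polynomial-size pairwise independent sample spaces, given by affine maps over a field of characteristic two. ∎

## 6. Proof of Proposition 2

The list contains the following sets.

1. **Stars:** each label, together with one neighbor from every variable that contains a neighbor.
2. **Rounded candidates:** the outputs of the procedures in Lemmas 6 and 7, run on every nonempty member of $\mathcal F_T$.
3. **Two-step sets,** for projection games only. For a left label $u$ and $\theta\in\{1,\dots,N\}$, start with the neighborhood $\Gamma(u)$. From each left variable add a label with the most neighbors in $\Gamma(u)$, provided it has at least $\theta$ of them. The projection property makes this an assignment.

### 6.1 Common setup

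Suppose $\delta_1<a+3\eta$. Some right label lies in at least $m/k_2$ edges of $H^*$, and these edges go to distinct variables. Its star has $|S\cap V_2|=1$ and $|S\cap V_1|=\operatorname{cov}(S)\ge m/k_2$. This proves the proposition in all three cases. The case $\delta_2<a+3\eta$ is symmetric. By (4), we may therefore assume $d_{1,0},d_{2,0}\ge a$.

For $x\in[0,a)$ define
$$Z_i(x)=\inf\{\lambda>\eta:\ell_i(\lambda)\le x\},\qquad Z=\max(Z_1,Z_2).$$
Each $Z_i$ is nonincreasing, with values in $[\eta,M]$. From now on $\mathbb E$ denotes the average over uniform $x\in[0,a)$. Fubini's theorem gives, for every $\mu\ge\eta$,
$$a\,\mathbb EZ_i\le a\eta+\int_\eta^\infty\ell_i(\lambda)\,d\lambda,\qquad\int_\mu^\infty\frac{(a-\ell_i(\lambda))^+}{\lambda^2}\,d\lambda=a\,\mathbb E\frac1{\max(Z_i,\mu)}. \tag{6}$$
The second formula also holds with $\max(\ell_1,\ell_2)$ and $Z$ in place of $\ell_i$ and $Z_i$.

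Inequality (5) now yields, for all $i$ and $n$,
$$a+I_0+a\,\mathbb EZ_i+\int_{\lambda_n}^\infty\frac{I(\lambda)}{\lambda^2}\,d\lambda+\xi_n\le1+O(\eta). \tag{7}$$

Put $z=\max(\mathbb EZ_1,\mathbb EZ_2)$. Let $n^*$ be the last stage at which both degree losses are less than $a$. Then
$$\text{for some }i,\quad Z_i(x)\ge\lambda_{n^*}\text{ for all }x. \tag{8}$$
This is trivial if $n^*=r$. Otherwise some $\ell_{i,n^*+1}\ge a$, so $\ell_i(\lambda)\ge a$ for all $\lambda\le\lambda_{n^*}$.

### 6.2 Part (a)

If some stage has $I_j+\max_i\ell_{i,j}\le a$, Lemma 6 gives the required assignment. Suppose instead that
$$I_j>a-\max_i\ell_{i,j}\quad\text{for all }j. \tag{9}$$
Then $I_0>a$. Apply (7) with $n=n^*$, using (6) and (8). This gives
$$a\,\bigl(2+z+\mathbb E[1/Z]\bigr)\le1+O(\eta). \tag{10}$$

We claim that $z\,\mathbb E[1/Z]\ge3/4$. Let $i(x)$ be the smallest index with $Z_{i(x)}(x)=Z(x)$, and put $f(x,y)=Z_{i(x)}(y)/Z(x)$. For independent uniform $x,y$,
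$$z\,\mathbb E[1/Z]\ge\mathbb Ef(x,y)=\tfrac12\,\mathbb E[f(x,y)+f(y,x)].$$
The sum in brackets is always at least $1$, because $f(x,y)\ge1$ when $y\le x$. When $i(x)=i(y)$, it equals $Z(y)/Z(x)+Z(x)/Z(y)\ge2$. This event has probability at least $1/2$, which proves the claim.

Since $z+3/(4z)\ge\sqrt3$, inequality (10) gives $(2+\sqrt3)a\le1+O(\eta)$. For large $M$ this contradicts $a>2-\sqrt3$.

### 6.3 Part (b)

If some stage $j\le n^*$ has $I_j+\ell_{1,j}+\ell_{2,j}\le2a$, Lemma 7 gives the required set. Otherwise $I_0>2a$, and
$$I(\lambda)\ge(a-\ell_1(\lambda))^++(a-\ell_2(\lambda))^+\qquad\text{for }\lambda>\lambda_{n^*}.$$
By symmetry, assume that (8) holds with $i=1$. Then $\lambda_{n^*}\le z$, and (6) and (7) give
$$a\left(3+z+\mathbb E\frac1{Z_1}+\mathbb E\frac1{\max(Z_2,z)}\right)\le1+O(\eta).$$

Jensen's inequality gives $\mathbb E[1/Z_1]\ge1/z$. For every $y\ge0$,
$$\frac1{\max(y,z)}\ge\frac1z-\frac y{4z^2}.$$
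This is clear for $y\le z$ and follows from the AM–GM inequality for $y>z$. Hence $\mathbb E[1/\max(Z_2,z)]\ge3/(4z)$.

Since $z+7/(4z)\ge\sqrt7$, we get $(3+\sqrt7)a\le1+O(\eta)$. For large $M$ this contradicts $a>(3-\sqrt7)/2$.

### 6.4 Part (c)

As in part (a), we may assume (9). The degree hypothesis gives $D_{1,0}\le\delta_1+o(1)$, so $J_{1,0}\le4\eta$ by (4). Lemma 4 and (4) then give
$$J_{1,j}\le5\eta\ \text{ for all }j,\qquad\int_\eta^\infty\ell_1(\lambda)\,d\lambda\le5\eta.$$

Let $n$ be the last stage with $n\le n^*$ and $\lambda_n\ge\sqrt\eta$. By monotonicity, $\ell_{1,n}(\sqrt\eta-\eta)\le5\eta$, so $\ell_{1,n}=O(\sqrt\eta)$.

Put $Y=\max(Z,\lambda_n)$. If $n=n^*$, then $Y=Z$ by (8). Otherwise $\lambda_n\le2\sqrt\eta$. In both cases $Y\le Z_1+Z_2+2\sqrt\eta$, so $\mathbb EY\le\mathbb EZ_2+O(\sqrt\eta)$ by (6). Inequality (7) with $i=2$, together with (6) and (9), gives
$$a\,\bigl(2+\mathbb E[Y+1/Y]\bigr)+\xi_n\le1+O(\sqrt\eta).$$
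Therefore
$$4a+\xi_n\le1+O(\sqrt\eta). \tag{11}$$

We show that either a two-step set works or $\xi_n\ge a-O(\sqrt\eta)$. Work at stage $n$ and omit its subscript.

For a left label $u$, let $H_u$ be the set of edges of $H^\circ$ whose right end is adjacent to $u$ in $H^\circ$. By Cauchy–Schwarz,
$$\sum_{u\in\pi_1(H^\circ)}|H_u|=\sum_{v\in\pi_2(H^\circ)}\deg_{H^\circ}(v)^2\ge|H^\circ|^2N^{-p_2}.$$
By (1), some $u$ has $|H_u|\ge N^{d_1+d_2-o(1)}$. Choose an edge $e\in H^\circ$ at $u$, and put
$$H'=H_u,\qquad G'=G^\circ\bigl[2,\,G^\circ[1,\{e\}]\bigr]\in\mathcal F_{t_n+3}.$$
Then $(G',H')$ is a pair and $|G'|\le4N^{D_1+D_2}$. Primes denote its parameters.

*Case 1: $d_1'\ge d_{1,0}-a$.* Let $S$ be the two-step set for $u$ and $\theta=N^{d_1'}$. Then
$$\operatorname{cov}(S)/|S\cap V_1|\ge\theta\ge N^{\delta_1-a-3\eta}.$$
The left labels of $H'^\circ$ lie in distinct variables, and each has at least $\theta$ neighbors in $\Gamma(u)$. So
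$$\operatorname{cov}(S)\ge|H'^\circ|\ge N^{d_1+d_2-o(1)}.$$
We also have $|S\cap V_2|=|\Gamma(u)|\le N^{\delta_1+o(1)}$, $d_1\ge\delta_1-O(\sqrt\eta)$ and $d_2\ge\delta_2-a-3\eta$. Hence
$$\operatorname{cov}(S)/|S\cap V_2|\ge N^{\delta_2-a-O(\sqrt\eta)}.$$
For large $M$, the assignment $S$ is as required.

*Case 2: $d_1'<d_{1,0}-a$.* Put $\omega=d_1-d_1'$, so that $\omega>a-\ell_{1,n}$. Since $D_1'\ge d_1'$,
$$q_1'\le D_1+D_2-d_1'+o(1),\qquad p_1'\ge d_1+d_2-d_1'-o(1).$$
Lemma 3(2) and (2) give
$$I+s-J_1-\omega\le(1+\lambda_n)(s-\omega)+3\tau.$$
Rearranging,
$$\xi_n\ge\omega-\frac{J_1+3\tau}{\lambda_n}\ge a-O(\sqrt\eta).$$
With (11), this gives $5a\le1+O(\sqrt\eta)$. For large $M$ this contradicts $a>1/5$.

This completes the proofs of Proposition 2 and Theorem 1. ∎

## 7. What remains open

Theorem 1 shows that the exponent $1/3$ can be beaten in the worst case for both Max-Rep and Min-Rep. It does not reach the log-density thresholds of [4].

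In parts (a) and (b), the remaining loss comes from the two sides losing degree at different stages of the chain. If $Z_1=Z_2$, the same calculations give the exponents $1/4$ and $3-2\sqrt2$. Whether these exponents can be attained on all instances remains open.

The running time is polynomial for fixed $\varepsilon$, but its exponent grows very quickly as $\varepsilon\to0$.
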